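\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\JS}{\mathcal Z}
\newcommand{\ep}{\epsilon}
\newcommand{\dt}{\delta}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\cel}{cel}
\DeclareMathOperator{\cer}{cer}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\diag}{diag}

\title{Exponential rank and exponential length for pure $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
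\maketitle

\begin{abstract}
Let $A$ be a unital simple pure $C^*$-algebra, for instance any unital simple $\JS$-stable one. We prove that for $u\in U_0(A)$ and $\ep>0$ there is a self-adjoint $h\in A$ with
$$\|u-e^{ih}\|<\ep\quad\text{and}\quad \|h\|\le\cel(u),$$
and we compute $\cel(u)$ from a determinant defined for quasitraces. Every unital pure $C^*$-algebra, simple or not, has exponential rank at most $2+\ep$. If its quasitraces are traces, then the unitaries in the closed commutator subgroup have exponential length at most $2\pi$. Examples show that simplicity, pureness and the condition on quasitraces cannot be dropped from the respective statements. One of them is a simple monotracial AH-algebra of infinite exponential rank.
\end{abstract}

\section{Introduction}

A unitary $u$ in the identity component $U_0(A)$ of a unital $C^*$-algebra is a finite product of exponentials. The exponential rank $\cer(A)$ records how many factors are needed, and the exponential length $\cel(u)$ records the total size of the exponents \cite{Ri}. The most one can ask of an approximation is that $u$ be a limit of single exponentials $e^{ih}$ with $\|h\|\le\cel(u)$. This holds for purely infinite simple algebras \cite{P1} and for algebras of real rank zero \cite{L1}, where the length is at most $\pi$.

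Lin \cite{L2} studied unital separable simple $\JS$-stable algebras of rational tracial rank at most one. He proved that $\cer(A)\le1+\ep$, and that a unitary in the closed commutator subgroup $CU(A)$ is a limit of exponentials with $\|h\|\le2\pi$. He also obtained $\cel(\JS)\le3\pi$. The constant $2\pi$ is optimal \cite{L2,PW}. Li, Li and Vel\'azquez Ruiz \cite{LLV} showed that it is attained in $\JS$, and extended the upper bound to AH-algebras with the ideal property and no dimension growth. Phillips \cite{P3} proved the bounds $\cel\le2\pi$ and $\cer\le2+\ep$ for tensor products with $\mathcal O_\infty$.

Recently Elliott, Li and Niu \cite{ELN1} showed that a large class of reduced free products has exponential rank $1+\ep$ and exponential length $\pi$ or $2\pi$. They use a classification of embeddings into separable simple exact monotracial algebras with stable rank one and strict comparison. For such algebras, and for simple nuclear $\JS$-stable algebras (see \cite{CGSTW}), the classification of maps provides a route to Lin's bounds. We do not claim the bounds as new in those cases.

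Here we assume only that $A$ is unital and \emph{pure}. This covers all unital $\JS$-stable algebras \cite{R2,W} and all unital simple infinite-dimensional algebras with strict comparison by traces \cite{Th}. No separability, exactness or condition on the trace simplex is needed. If $A$ is simple, we show (Theorem \ref{simple}) that for all $u\in U_0(A)$ and $\ep>0$ there is $h\in A_{s.a.}$ with
\begin{equation}\label{I1}
\|u-e^{ih}\|<\ep\quad\text{and}\quad\|h\|\le\cel(u).
\end{equation}
The bound on $\|h\|$ is the best possible for each individual $u$. We also give a formula for $\cel(u)$. It involves a determinant $\Delta(u)$, which extends that of de la Harpe and Skandalis \cite{HS} to quasitraces. The extension matters, because quasitraces need not be traces \cite{OAI}.

Without simplicity, we show (Theorem \ref{general}) that
\begin{equation}\label{I2}
\cer(A)\le2+\ep\quad\text{and}\quad\|\Delta(u)\|\le\cel(u)\le\|\Delta(u)\|+2\pi .
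\end{equation}
If the quasitraces of $A$ are traces, it follows that $\cel_{CU}(A)\le2\pi$. Equality holds whenever the image of $K_0(A)$ is not dense in $\Aff(T(A))$ (Theorem \ref{CU}). We also get $\cel(\JS)=2\pi$.

Section 7 shows that the hypotheses are needed. We give a non-simple $\JS$-stable algebra in which (\ref{I1}) fails. Using \cite{OAI}, we give a simple $\JS$-stable algebra with $\cel_{CU}(A)=\infty$. Finally, we construct a unital simple AH-algebra with a unique trace such that
$$\cer(A)=\cel_{CU}(A)=\infty .$$
We know of no earlier simple algebra with exponential rank greater than $1+\ep$. We do not decide whether $2+\ep$ in (\ref{I2}) can be replaced by $2$.

The proofs use no classification theorem. As in \cite{L2}, the determinant is adjusted by lifting the spectral distribution of $u$ to the real line. We make the adjustment inside $u$, and then show that a unitary with the right determinant can be perturbed to have a gap in its spectrum. Several ingredients have precedents. Lemmas \ref{div} and \ref{real} are variants of known results on ranks \cite{ERS}. Lemma \ref{interp} is a non-simple form of the tracial oscillation theorem of \cite{L3}. Lemma \ref{model} uses spectral sections in the sense of \cite{MP}. Multiplying by a unitary with large spectrum, as in Lemma \ref{flat}, is in the spirit of \cite{P3}.

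\section{Notations}

\begin{df}\label{Dunit}
All algebras denoted by $A$ are unital. We write $CU(A)$ for the closure of the commutator subgroup of $U_0(A)$. For $u\in U_0(A)$ put
$$\cel(u)=\inf\Big\{\sum\|h_j\|: u=e^{ih_1}\cdots e^{ih_k},\ h_j\in A_{s.a.}\Big\}.$$
Its suprema over $U_0(A)$ and $CU(A)$ are $\cel(A)$ and $\cel_{CU}(A)$. We write $\cer(A)\le k+\ep$ if products of $k$ exponentials are dense in $U_0(A)$, and $\cer(A)=\infty$ if this holds for no $k$. The function $\cel$ is subadditive and continuous. If $\cel(u)<\pi$, then $-1\notin\spec(u)$ and $\|\log u\|\le\cel(u)$ \cite{Ri}. Hence $\cel(u)<k\pi$ implies that $u$ is a product of $k$ exponentials.

By the Trotter formula, $h\mapsto e^{ih}CU(A)$ is a continuous homomorphism on $A_{s.a.}$. It kills $vhv^*-h$ for $v\in U_0(A)$. By the Hahn--Banach theorem,
\begin{equation}\label{inCU}
e^{ih_1}\cdots e^{ih_k}\in CU(A)\quad\text{if every tracial state vanishes on }h_1+\dots+h_k .
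\end{equation}
\end{df}

\begin{df}
Let $QT(A)$ be the set of normalized $2$-quasitraces, extended to each $M_n(A)$ with $\tau(1_n)=n$. It is empty or a Choquet simplex \cite{BH}, so $\Aff(QT(A))$ has the Riesz decomposition property. Each $\tau$ is order preserving, satisfies $\tau(x^*x)=\tau(xx^*)$, and is linear on commutative subalgebras. It is also linear on unital exact subalgebras \cite{Ha}. Let $\rho:K_0(A)\to\Aff(QT(A))$ be the pairing.

For a normal matrix $x$ over $A$, let $\mu_x$ be its spectral measure with respect to $\tau$. For any matrix $x$, put $d(x)=\mu_{x^*x}((0,\infty))$. We regard $\tau(x)$, $\mu_x$ and $d(x)$ as functions of $\tau$. \emph{All relations between such functions are required to hold at every $\tau\in QT(A)$.} They are vacuous if $QT(A)=\emptyset$, in which case $\Aff(QT(A))=0$.

The function $d(x)$ is lower semicontinuous, and $d(x)=d(x^*)$, $d(x+y)\le d(x)+d(y)$, $d(xy)\le\min\{d(x),d(y)\}$. For a positive contraction $e$,
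$$\mu_e(\{1\})\le\tau(e)\le d(e)=\mu_e(\{1\})+d(e-e^2).$$
If $x\le y$ are self-adjoint, then $(x-t)_+$ is Cuntz subequivalent to $(y-t)_+$ for all $t$. Therefore
\begin{equation}\label{weyl}
\tau(f(x))\le\tau(f(y))\quad\text{for every continuous non-decreasing }f .
\end{equation}
\end{df}

\begin{df}\label{Dpure}
The algebra $A$ is \emph{pure} if its Cuntz semigroup is almost unperforated and almost divisible. That is, $(n+1)x\le ny$ implies $x\le y$, and for $x'\ll x$ and $n\ge1$ there is $y$ with $ny\le x$ and $x'\le(n+1)y$.

Write $\her(b)$ for the hereditary subalgebra generated by $b$. We use two standard facts about positive matrices $a,b$ over $A$.
\begin{itemize}
\item[(C1)] If $A$ is pure, $b$ is full and $d(a)<d(b)$, then $a\precsim b$ \cite{R2,ERS}.
\item[(C2)] Suppose $a\precsim b$, $c\ge0$ and $g(a)c=c$ for a continuous $g:[0,\infty)\to[0,1]$ vanishing near $0$. Then $c=x^*x$ for some $x$ with $xx^*\in\her(b)$ \cite[Proposition 2.4]{R1}.
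\end{itemize}
Throughout, $\phi(t)=(2t-1)_+$ and $\psi(t)=\min\{2t,1\}$ on $[0,1]$. Note that $\phi\psi=\phi$.
\end{df}

\begin{df}
For $z\in\T$ and $r\in\R$, let $L^+_r(z)$ be the largest $s\le r$ with $e^{is}=z$, and let $L^-_r(z)$ be the smallest such $s\ge r$. For $g\in C_c(\R)$ put $\Per(g)(e^{is})=\sum_{l\in\Z}g(s+2\pi l)$.

A \emph{window} is an interval $W=(\alpha,\beta)$ with $0<\beta-\alpha\le2\pi$. We also write $W$ for its image in $\T$. Let $f_W$ be $0$ on $(-\infty,\alpha]$, $1$ on $[\beta,\infty)$, and affine in between. Define $\ell_W\in C(\T)$ by $\ell_W(e^{is})=s-2\pi f_W(s)$ for $\beta-2\pi\le s\le\beta$. Then
\begin{align}
&L^-_{\alpha-2\pi}\le\ell_W\le L^+_\beta,\label{ell1}\\
&s-\ell_W(e^{is})=2\pi\sum_{l\ge0}f_W(s-2\pi l)-2\pi\sum_{l\ge1}\big(1-f_W(s+2\pi l)\big),\label{ell2}\\
&\ell_{W'}-\ell_W=2\pi\Per(f_W-f_{W'})\quad\text{for any two windows}.\label{ell3}
\end{align}
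An open arc is \emph{full} for a unitary $u$ if it meets the spectrum of $u$ in every nonzero representation. In that case its $\mu_u$-measure has a positive lower bound on $QT(A)$, by compactness.
\end{df}

\begin{df}
For a homomorphism $\gamma:C_0(0,1)\to M_n(A)$, let $E_\gamma$ be the Hilbert module $\overline{\gamma(C_0(0,1))A^n}$. Write $\gamma\cong\gamma'$ if some unitary $E_\gamma\to E_{\gamma'}$ intertwines $\gamma$ and $\gamma'$. Such a unitary induces an isomorphism between the hereditary subalgebras generated by the two ranges. This isomorphism preserves quasitraces and generated ideals.

For a positive contraction $a$, put $\gamma_a(g)=g(a)$. For a unitary $u$ and a window $W$, put $\gamma_u^W(g)=\Per(g\circ f_W)(u)$. A \emph{filling} of $u$ over $W$ is a positive contraction $a$ in some $M_n(A)$ with $\gamma_a\cong\gamma_u^W$.
\end{df}

\section{Almost projections}

In this section $A$ is pure.

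\begin{lem}\label{div}
Let $b\in M_k(A)$ be a positive contraction, $n\ge1$ and $\eta>0$. There are mutually orthogonal positive contractions $c_i=x_ix_i^*\in\her(b)$, $1\le i\le n$, with $x_1^*x_1=\dots=x_n^*x_n$, such that $c=\sum c_i$ satisfies
$$d(c-c^2)<\eta\quad\text{and}\quad|\tau(c)-\tau(b)|<\eta .$$
Moreover, each $c_i$ has norm one in every representation in which $\|b\|>1/2$.
\end{lem}

\begin{proof}
Take $N>4$ with $4k/N<\eta$, and put $z_l=[(b-l/N)_+]$. Then $z_{l+1}\ll z_l$ and
$$\tau(b)\le\frac1N\sum_{l=0}^{N-1}d(z_l)\le\tau(b)+\frac kN .$$
For $0\le l\le N-2$, almost divisibility gives $y_l'\ll y_l$ with $nNy_l\le z_l$ and $z_{l+2}\le(nN+1)y_l'$. Put $y=\sum y_l$ and $y'=\sum y_l'$. Since $N(ny)\le(N-1)[b]$, we have $ny\le[b]$. Also
$$\tau(b)-3k/N\le n\,d(y')\le n\,d(y)\le\tau(b)+k/N .$$

Write $y=[a]$ and choose $t>0$ with $y'\le[(a-2t)_+]$. Let $g:[0,\infty)\to[0,1]$ be continuous, $0$ on $[0,t]$ and $1$ on $[2t,\infty)$. By (C2) there are $x_i$ with $x_i^*x_j=\dt_{ij}g(a)$ and $x_ix_i^*\in\her(b)$. Then $n\,d(y')\le\mu_c(\{1\})\le d(c)\le n\,d(y)$, which gives both estimates. In a representation with $\|b\|>1/2$, the class $z_2$ is nonzero. Hence so are $y'$ and $(a-2t)_+$, and $\|g(a)\|=1$.
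\end{proof}

\begin{lem}\label{real}
Let $0\le f\in\Aff(QT(A))$ and $\eta>0$. There is a positive contraction $e$ in some $M_n(A)$ with $d(e-e^2)<\eta$ and $|\tau(e)-f|<\eta$.
\end{lem}

\begin{proof}
Put $\theta=\eta/9$. Consider the functions $\tau(b)-\tau(b')$, where $b,b'$ are positive contractive matrices. They form a linear subspace which contains the constants and separates points, so they are dense in $\Aff(QT(A))$. Choose $b,b'$ with $f+4\theta<\tau(b)-\tau(b')<f+5\theta$. Adding a direct summand $1$ to both, we may assume that $\|b\|=1$ in every nonzero representation.

Let $c,c'$ be given by Lemma \ref{div} for $b,b'$, with $n=1$ and tolerance $\theta$. Then $\phi(c)$ is full and $d(c')<\mu_c(\{1\})\le d(\phi(c))$. So there is $x$ with $x^*x=\phi(c')$ and $xx^*\in\her(\phi(c))$. Since $\psi(c)$ acts as a unit on $xx^*$, the element $e=\psi(c)-xx^*$ is a positive contraction. It satisfies $d(e-e^2)<2\theta$ and $|\tau(e)-f|<9\theta$.
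\end{proof}

Let $a,e\in M_n(A)$ be positive contractions. We say that $e$ \emph{interpolates} $a$ if $e\in\her(a)$ and $eg(a)=g(a)$ for some continuous $g:[0,1]\to[0,1]$ with $g(0)=0$ and $g(1)=1$. Then $e-g(a)$ is positive and lies in both $\her(a)$ and $\her(1-a)$. Hence
\begin{equation}\label{inher}
e-a\in\her(a-a^2).
\end{equation}

\begin{lem}\label{interp}
For every positive contraction $a\in M_n(A)$ and every $\eta>0$, there is $e$ interpolating $a$ with $d(e-e^2)<\eta$.
\end{lem}

\begin{proof}
Fix a large $N$ and a small $\theta>0$. Choose positive contractions $c_l=g_l(a)$, for $-1\le l\le N+2$, with $g_l(0)=0$, $g_l(1)=1$ and $g_{l+1}g_l=g_l$. Put $Q_0=0$.

Suppose that $Q_{l-1}\in\her(c_{l-1})$ is a positive contraction. Then $c_l-\psi(Q_{l-1})$ is a positive contraction orthogonal to $\phi(Q_{l-1})$. Apply Lemma \ref{div} to it, with one summand and tolerance $\theta$, to get $q_l$. Put $Q_l=\phi(Q_{l-1})+q_l\in\her(c_l)$. By induction,
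$$d(Q_l-Q_l^2)\le l\theta\quad\text{and}\quad\tau(Q_l)\ge\tau(c_l)-l\theta\qquad(1\le l\le N).$$
Since $(1-Q_l)c_0=(c_{l+1}-Q_l)c_0$ and $c_{l+1}Q_l=Q_l$, we obtain
$$d((1-Q_l)c_0)\le d(c_{l+1})-\mu_{Q_l}(\{1\})\le\tau(c_{l+2})-\tau(c_l)+2N\theta .$$

Now $1-Q_l=(1-q_l)(1-\phi(Q_{l-1}))$, and $1-\phi(t)$ is a continuous multiple of $1-t$. So $d((1-Q_l)c_0)$ is non-increasing in $l$. Averaging over $l$ gives, for $Q=Q_N$,
$$d((1-Q)c_0)\le2n/N+2N\theta .$$
Put $e=1-(1-c_0)(1-Q)(1-c_0)$. It is a positive contraction in $\her(a)$ with $ec_{-1}=c_{-1}$. We have
$$e-Q=(1-Q)c_0+c_0(1-Q)(1-c_0),\qquad e-e^2=Q-Q^2+(1-e)(e-Q)-(e-Q)Q .$$
Therefore $d(e-e^2)\le8n/N+9N\theta$, which can be made less than $\eta$.
\end{proof}

\begin{lem}\label{proj}
Let $a\in M_n(A)$ be a positive contraction whose spectrum meets $(0,3/4)$ in every nonzero representation. Let $p_0$ be a full projection in a matrix algebra over $A$. Suppose that, for some $\eta>0$,
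$$\mu_a((3/4,1])+\eta\le\tau(p_0)\le d(a)-\eta .$$
Then some projection interpolates $a$.
\end{lem}

\begin{proof}
Let $e$ interpolate $(4a-3)_+$ with $d(e-e^2)<\eta$. Thus $eb=b$, where $b=g(a)$ with $0\le g\le1$, $g(0)=0$ and $g(1)=1$. Put $e_1=\phi(e)$. Since $d(e)<\tau(p_0)$, (C1) and (C2) give a contraction $y=p_0y$ such that $y^*y$ acts as a unit on $e_1$. Put $e_2=ye_1y^*\le p_0$ and
$$b_0=\min\{4a/3,1\}-\psi(e)\in\her(a).$$
Then $b_0$ is positive and orthogonal to $e_1$. It is full by the assumption on the spectrum of $a$. Moreover,
$$d(p_0-e_2)=\tau(p_0)-\mu_e(\{1\})<d(a)-d(e)\le d(b_0).$$
So there is $z$ with $z^*z=(p_0-e_2-1/2)_+$ and $zz^*\in\her(b_0)$.

Put $x=e_1y^*+z$. Then $x^*x=e_2^2+(p_0-e_2-1/2)_+$ is invertible in the corner of $p_0$. Hence $p=x(x^*x)^{-1}x^*$ is a projection in $\her(a)$. From $e_1b=b$ we get $e_2yb=yb$, so $zyb=0$ and $xyb=b$. Thus $pb=b$.
\end{proof}

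\section{A determinant for quasitraces}

In this section $A$ is any unital $C^*$-algebra.

\begin{lem}\label{glue}
Let $a\in M_n(A)$ and $b\in M_k(A)$ be positive contractions with $\gamma_a\cong\gamma\oplus\gamma_b$. There is a positive contraction $a'$ with $\gamma_{a'}\cong\gamma$ and $\tau(a')=\tau(a)+\tau(1-b)$.
\end{lem}

\begin{proof}
Let $V:E_{\gamma_b}\to E_{\gamma_a}$ be the isometry given by the equivalence. Put $y=V(b-b^2)^{1/2}\in M_{n,k}(A)$, so that $ay=yb$ and $y^*y=b-b^2$. Define
$$a'=\begin{pmatrix}a&y\\y^*&1-b\end{pmatrix}.$$
Then $a'-a'^2=\diag(a-a^2-yy^*,0)\ge0$. So $a'$ is a positive contraction, and $E_{\gamma_{a'}}$ is the complement of the range of $V$ in $E_{\gamma_a}$. On this module $a'$ acts as $a$, so $\gamma_{a'}\cong\gamma$.

Consider the unital algebra generated by $a\oplus b$, $1_n\oplus0$ and the off-diagonal element $y$. In it $a\oplus b$ is central, and the irreducible representations have dimension at most two. Thus $\tau$ is a trace on this algebra, and the formula for $\tau(a')$ follows.
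\end{proof}

Let $E=L^2[0,1]\otimes A$, a Hilbert $A$-module with orthonormal basis $e_j(t)=e^{2\pi ijt}$. Let $\Pi_m$ be the projection onto the span of the $e_j$ with $|j|\le m$. Put $\Lambda_m=\diag(2\pi j)_{|j|\le m}$.

\begin{lem}\label{model}
Let $\xi:[0,1]\to U(A)$ be a smooth path from $1$ to $u$. Let $K$ be multiplication by $-i\xi^*\xi'$ on $E$, and put $K_m=\Pi_mK\Pi_m\in M_{2m+1}(A)$. Let $T>0$ and $c(s)=\max\{-T,\min\{s,T\}\}$. For all large $m$ there are self-adjoint $H_m\in M_{2m+1}(A)$ such that
\begin{itemize}
\item[(1)] $f_W(H_m)$ is a filling of $u$ over $W$, for every window $W\subset(-T,T)$;
\item[(2)] $\|H_m-c(\Lambda_m+K_m)\|\to0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $D_0$ be the regular self-adjoint operator with $D_0e_j=2\pi je_j$, and let $D=D_0+K$. It has compact resolvent, and $D\zeta=-i\xi^*(\xi\zeta)'$ for every $C^1$ function $\zeta$ with $\zeta(0)=\zeta(1)$. For $g\in C_c(\R)$ define $X(g)\in E$ by
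$$X(g)(t)=\xi(t)^*\Per\big(s\mapsto g(s)e^{ist}\big)(u).$$
Then $X(g)(0)=X(g)(1)$, $DX(g)=X(sg)$ and $\langle X(g),X(g')\rangle=\Per(\bar gg')(u)$. Consequently $f(D)X(g)=X(fg)$ for $f\in C_0(\R)$.

For each $s$, the functions $e^{i(s+2\pi l)t}$, $l\in\Z$, form a basis of $L^2[0,1]$. By a partition of unity on $\T$, the elements $X(g)b$, $b\in A$, therefore span a dense submodule of $E$. It follows that, for a window $W$, the map $X(g)b\mapsto\Per(g)(u)b$, $g\in C_c(W)$, extends to a unitary
\begin{equation}\label{Dfill}
\overline{C_0(W)(D)E}\to E_{\gamma_u^W}
\end{equation}
which intertwines $f(D)$ and $\Per(f)(u)$ for $f\in C_0(W)$.

Put $D_m=D_0+K_m$. For real $r$ with $|r|\ge1$,
$$(D_m+ir)^{-1}-(D+ir)^{-1}=(D+ir)^{-1}(K-K_m)(D_m+ir)^{-1}.$$
This has norm at most $2\|K\|/r^2$. It tends to $0$ in norm, since $(D+ir)^{-1}$ is compact and $K_m\to K$ strictly. We use the formula
$$\frac{s}{\sqrt{1+s^2}}=\frac1\pi\int_0^\infty\big((s+ir)^{-1}+(s-ir)^{-1}\big)\,d\lambda,\qquad r=\sqrt{1+\lambda^2}.$$
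With dominated convergence, it gives $\|f(D_m)-f(D)\|\to0$ for the function on the left. The same then holds for all $f\in C([-\infty,\infty])$.

Let $P_\pm$ be the projection onto the closed span of the $e_j$ with $\pm j>m$. Let $g_+$ be continuous, $0$ on $(-\infty,T]$ and $1$ on $[T+1,\infty)$, and put $g_-(s)=g_+(-s)$. For large $m$ we have $g_\pm(D_m)P_\pm=P_\pm$. So $\|g_\pm(D)P_\pm-P_\pm\|\to0$. Hence $g_\pm(D)P_\pm$ has a range projection $P'_\pm$, and $\|P'_\pm-P_\pm\|\to0$. Moreover $P_+'P_-'=0$ and $c(D)P'_\pm=\pm TP'_\pm$.

Put $\Pi'=1-P_+'-P_-'$, and choose unitaries $V_m\to1$ with $V_m^*\Pi'V_m=\Pi_m$. Then $H_m=V_m^*c(D)\Pi'V_m$ satisfies (2). For $f\in C_0(-T,T)$ we have $f(H_m)=V_m^*f(D)V_m$. So (1) follows from (\ref{Dfill}).
\end{proof}

\begin{df}
For $u\in U_0(A)$, let $\Delta(u)\subset\Aff(QT(A))$ be the set of all functions
\begin{equation}\label{Det}
\tau(\ell_W(u))+2\pi\big(\tau(a)-\tau(p)\big),
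\end{equation}
where $W$ is a window, $a$ is a filling of $u$ over $W$, and $p$ is a projection in a matrix algebra over $A$. Put $\|\Delta(u)\|=\inf\{\|F\|:F\in\Delta(u)\}$. For $R>0$, say that $u$ is \emph{$R$-admissible} if some $F\in\Delta(u)$ satisfies
$$\int L^-_{-R}\,d\mu_u\le F\le\int L^+_R\,d\mu_u .$$
\end{df}

\begin{lem}\label{det}
Let $u\in U_0(A)$.
\begin{itemize}
\item[(1)] $\Delta(u)$ is a coset of $2\pi\rho(K_0(A))$. Each of its elements has the form (\ref{Det}) for any prescribed $W$, with $p$ full.
\item[(2)] If $k\in A_{s.a.}$ and $uk=\lambda k$ with $\lambda\in\T$, then $\Delta(ue^{ik})=\Delta(u)+\tau(k)$. In particular, $\tau(k)\in\Delta(e^{ik})$.
\item[(3)] For $b\in A_{s.a.}$, the cosets $\Delta(e^{ib}u)$ and $\Delta(u)$ are at distance at most $\|b\|$.
\item[(4)] If $\cel(u)<R$, then $u$ is $R$-admissible. In particular, $\|\Delta(u)\|\le\cel(u)$.
\item[(5)] If $QT(A)=T(A)$ and $u\in CU(A)$, then $\|\Delta(u)\|=0$.
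\end{itemize}
\end{lem}

\begin{proof}
(1) Fillings exist by Lemma \ref{model}. If $a,b$ are fillings over the same $W$, apply Lemma \ref{glue} with $\gamma=0$. Then $a'$ is a projection, so $\tau(a)-\tau(b)\in\rho(K_0(A))$. The direct sum of a filling and a projection is again a filling. So each $W$ gives exactly one coset, and $p$ can be taken full.

By Lemma \ref{model}(1) and a partition of unity, $\tau(f(H_m))=\tau(\Per(f)(u))$ for $f\in C_0(-T,T)$. By (\ref{ell3}), the function
$$F_m=\tau(\ell_W(u))+2\pi\big(\tau(f_W(H_m))-m\big)$$
does not depend on the window $W\subset(-T,T)$. As $T$ is arbitrary, all windows give the same coset.

(2) Translating the window shows that $\Delta(e^{i\theta}u)=\Delta(u)+\theta$. So we may assume $\lambda=1$. Take $W=(\pi/2,\pi)$. Then $\ell_W(1)=0$, and
$$\ell_W(ue^{ik})=\ell_W(u)+\ell_W(e^{ik}),\qquad\gamma^W_{ue^{ik}}\cong\gamma_u^W\oplus\gamma^W_{e^{ik}} .$$
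For large $M$, the element $b=\bigoplus_{|l|\le M}f_W(k-2\pi l)$ is a filling of $e^{ik}$. By (\ref{ell2}), $2\pi(\tau(b)-M)=\tau(k)-\tau(\ell_W(e^{ik}))$. Now apply Lemma \ref{glue} to $b$ and a filling of $ue^{ik}$. The last assertion is the case $u=1$, since $0\in\Delta(1)$.

(3) Apply Lemma \ref{model}, with $T$ large, to a path $\xi(t)$ from $1$ to $u$ and to $e^{itb}\xi(t)$. Mark the data of the second path by primes. Then $K'=K+\xi^*b\xi$, so $K_m'\le K_m+\|b\|$. Let $\theta>\|b\|$ and $W=(0,2\pi)$. By Lemma \ref{model}(2) and (\ref{weyl}),
$$\tau(f_W(H_m'))\le\tau(f_{W-\theta}(H_m))\quad\text{for large }m .$$
The functions $\ell_W$ and $\ell_{W-\theta}$ are the constants $0$ and $-\theta$. Hence $F_m'\le F_m+\theta$. Similarly $F_m\le F_m'+\theta$.

(4) Write $u=\prod e^{ih_j}$ with $L=\sum\|h_j\|<R$. Take $\xi(t)=\prod e^{ith_j}$ and $T>R+2\pi$. Then $\Lambda_m-L\le\Lambda_m+K_m\le\Lambda_m+L$. Choose windows $W=(\alpha,R)$ with $\alpha>L$ and $W'=(2\pi-R,\beta)$ with $\beta<2\pi-L$. By Lemma \ref{model}(2) and (\ref{weyl}), for large $m$,
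$$\tau(f_W(H_m))\le m\le\tau(f_{W'}(H_m)).$$
So $\tau(\ell_{W'}(u))\le F_m\le\tau(\ell_W(u))$, and (\ref{ell1}) shows that $u$ is $R$-admissible. Also $|F_m|\le R$.

(5) Let $\mathrm{Det}$ be the de la Harpe--Skandalis determinant \cite{HS}, taken modulo the closure of $2\pi\rho(K_0(A))$ and normalized by $\mathrm{Det}(e^{ih})=\tau(h)$. It is a continuous homomorphism, so it vanishes on $CU(A)$. Let $a\in M_n(A)$ be a filling of $u$ over $W$, and let $g(t)=e^{2\pi it}-1$. Then
$$w:=ue^{-i\ell_W(u)}=1+\gamma_u^W(g),\qquad e^{2\pi ia}=1+\gamma_a(g).$$
Let $V$ implement $\gamma_u^W\cong\gamma_a$. Put $z_j=V\gamma_u^W(g_j)$, where $(g_j)$ is an approximate unit of $C_0(0,1)$, and regard $z_j$ as an off-diagonal element of $M_{1+n}(A)$. The unitaries $\exp(\frac\pi2(z_j-z_j^*))$ conjugate $w\oplus1_n$ to $1\oplus e^{2\pi ia}$ in the limit. Hence $\mathrm{Det}(u)=\tau(\ell_W(u))+2\pi\tau(a)$, and (5) follows.
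\end{proof}

\section{Exponential rank}

\begin{lem}\label{surg}
Let $a$ be a filling of a unitary $u$ over a window $W$ of length $|W|<2\pi$, and let $e$ interpolate $a$. Let $B$ be the hereditary subalgebra generated by the range of $\gamma_u^W$. There is a unitary $u_1\in u+B$ such that
\begin{itemize}
\item[(1)] $\|u_1-u\|\le|W|$, and $g(u_1)=g(u)$ for all $g\in C(\T)$ vanishing on $W$;
\item[(2)] $\mu_{u_1}(W)=d(e-e^2)$, and $\spec(u_1)\cap W=\emptyset$ if $e$ is a projection.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Theta:\her(a-a^2)\to B$ be the isomorphism given by the filling. Let $\omega(t)=e^{i(\alpha+t|W|)}$, where $\alpha$ is the left endpoint of $W$. By (\ref{inher}) we can define
$$\Psi(g)=g(u)+\Theta\big(g(\omega(e))-g(\omega(a))\big),\qquad g\in C(\T).$$
The algebra $C=C^*(u,B)$ contains $B$ as an ideal and embeds in $M(B)\oplus C/B$. In $M(B)$ we have $u=\Theta(\omega(a))$. So the two components of $\Psi(g)$ are $\Theta(g(\omega(e)))$ and the image of $g(u)$. Thus $\Psi$ is a unital homomorphism, and $\Psi(g)=g(u_1)$ for a unitary $u_1$. Statement (1) is immediate. For $g\in C_0(W)$ we have $g(u_1)=\Theta(g(\omega(e)))$, which gives (2).
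\end{proof}

For the rest of this section $A$ is pure. Applying Lemmas \ref{interp} and \ref{surg} to one arc after another, we obtain the following. The successive changes lie in orthogonal hereditary subalgebras.

\begin{lem}\label{thin}
Let $u\in U_0(A)$ and $\eta>0$. Let $S$ be a finite union of disjoint open arcs, each of length at most $\ep<1$. There is $u_1\in U_0(A)$ with $\|u_1-u\|\le\ep$ and $\mu_{u_1}(S)<\eta$, such that $g(u_1)=g(u)$ for all $g\in C(\T)$ vanishing on $S$.
\end{lem}

\begin{lem}\label{cut}
Let $0<\dt<1/10$, $J_i=(i\dt,(i+1)\dt)$, $W=(\dt,5\dt)$ and $\sigma>0$. Let $v\in U_0(A)$. Suppose that $J_1$ is full for $v$, that $\mu_v(J_1),\mu_v(J_3)\ge\sigma$, and that
$$|F-\tau(\ell_{J_2}(v))|\le\pi\sigma\quad\text{for some }F\in\Delta(v).$$
Then there is a unitary $v_1$ with $\|v_1-v\|\le4\dt$ and $\spec(v_1)\cap W=\emptyset$, such that $v_1k=k$ whenever $vk=k$.
\end{lem}

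\begin{proof}
Write $F=\tau(\ell_W(v))+2\pi(\tau(a)-\tau(p_0))$, with $a$ a filling over $W$ and $p_0$ full. We have $f_{J_2}=g\circ f_W$, where $g$ is $0$ on $[0,1/4]$, $1$ on $[1/2,1]$, and affine in between. By (\ref{ell3}),
$$F-\tau(\ell_{J_2}(v))=2\pi\big(\tau(g(a))-\tau(p_0)\big).$$
So $|\tau(g(a))-\tau(p_0)|\le\sigma/2$. The intervals $(0,1/4)$ and $(1/2,3/4)$ in the spectrum of $a$ correspond to $J_1$ and $J_3$. Hence
$$\mu_a((3/4,1])\le\tau(g(a))-\sigma,\qquad d(a)\ge\tau(g(a))+\sigma .$$
By Lemma \ref{proj}, some projection interpolates $a$. Apply Lemma \ref{surg}. If $vk=k$, then $Bk=0$, and so $v_1k=k$.
\end{proof}

The next lemma is the main step. We split off from $u$ an exponential $e^{ik}$ whose determinant is chosen so that Lemma \ref{cut} applies to the remainder.

\begin{lem}\label{main}
Let $R\ge\pi$, $0<\dt<1/10$ and $\sigma>0$. Let $\Gamma\subset\T$ be the image of $(2\pi-R-6\dt,\,R+3\dt)$. There is $\ep_0>0$, depending only on $R$, $\dt$ and $\sigma$, with the following property. Let $A$ be pure and let $u\in U_0(A)$ be $R$-admissible. Suppose that
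\begin{itemize}
\item[(a)] every open arc in $\Gamma$ of length $\ep_0$ is full for $u$;
\item[(b)] $\mu_u(J)\ge\sigma$ for every open arc $J\subset\Gamma$ of length $\dt/2$.
\end{itemize}
Then there is $h\in A_{s.a.}$ with $\|h\|\le R+2\dt$ and $\|u-e^{ih}\|\le5\dt$.
\end{lem}

\begin{proof}
Multiply $u$ by $e^{-is_0}$, where $s_0=2\pi-R-5\dt$. Put $\alpha=5\dt-2\pi$ and $\beta=R-s_0\ge5\dt$. Now $\Gamma$ is the image of $(-\dt,\beta+3\dt)$, and some $F\in\Delta(u)$ satisfies
$$\int L^-_\alpha\,d\mu_u\le F\le\int L^+_\beta\,d\mu_u .$$
It suffices to find $h$ with $\spec(h)\subset[\alpha,\beta+2\dt]$ and $\|u-e^{ih}\|\le5\dt$.

Let $J_i$ be as in Lemma \ref{cut}. Put
$$\ell=\ell_{J_2},\qquad\ell'=\ell_{(\beta+\dt,\beta+2\dt)},\qquad G(s)=s-\ell(e^{is}),\qquad\Phi=F-\tau(\ell(u)).$$
The function $G$ is Lipschitz and non-decreasing, and it vanishes on $[3\dt-2\pi,2\dt]$. By (\ref{ell1}), $\ell\le L^-_\alpha$ and $\ell'\ge L^+_\beta+2\pi1_{(\beta,\beta+\dt)}$. With (b) this gives
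\begin{equation}\label{Phi}
0\le\Phi\le\beta+2\pi,\qquad\tau((\ell'-\ell)(u))\ge\Phi+2\pi\sigma .
\end{equation}
Put $\kappa=\sigma/(\beta+2\pi+\sigma)$. Let $q$ be a large integer, $\ep=2\pi/q$ and $\ep_0=\ep/2$. We write $o(1)$ for functions on $QT(A)$ whose norms have a bound that depends only on $R,\dt,\sigma,q$ and tends to $0$ as $q\to\infty$.

\emph{Step 1: dividing the determinant among small arcs.}
For $j\in\Z/q$, let $\lambda_j=e^{ij\ep}$. Let $I_j$ and $I_j'$ be the open arcs centred at $\lambda_j$ of lengths $\ep$ and $\ep/2$. Let $\mathcal J$ be the set of those $j$ for which $\lambda_j=e^{is}$ with $s\in[0,\beta+2\dt]$. By (a), there is $\sigma'>0$ with $\mu_u(I_j')\ge\sigma'$ for $j\in\mathcal J$. Choose $\eta>0$ with $4q\eta<\min\{\ep,\kappa\sigma'\}$.

Apply Lemma \ref{thin} to the $q$ open arcs lying between the $I_j'$, and call the result $u_1$. The hereditary subalgebras $A_j$ generated by $C_0(I_j)(u_1)$ are mutually orthogonal, and they are full for $j\in\mathcal J$. Let $r_j=\tau(f_j(u_1))$, where $f_j\in C_0(I_j)$ has values in $[0,1]$ and equals $1$ on $I_j'$. Then $1-\eta<\sum r_j\le1$, and $r_j\ge\sigma'$ for $j\in\mathcal J$. For each fixed $g\in C(\T)$,
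\begin{equation}\label{riem}
\sum_jg(\lambda_j)r_j=\tau(g(u))+o(1).
\end{equation}

Put $s_j=L^+_{\beta+2\dt}(\lambda_j)$. Then $G(s_j)\ge0$, and $G(s_j)\ge(\ell'-\ell)(\lambda_j)$ by (\ref{ell1}). For large $q$, (\ref{Phi}) and (\ref{riem}) give $\sum G(s_j)r_j\ge\Phi+\sigma$. Hence
$$0\le\Phi\le(1-\kappa)\sum_jG(s_j)r_j .$$
By Riesz decomposition there are $t_j\in\Aff(QT(A))$ with
$$0\le t_j\le(1-\kappa)r_j,\qquad\sum_jG(s_j)t_j=\Phi .$$
We take $t_j=0$ when $G(s_j)=0$. For the other $j$ we have $s_j>2\dt$, and Lemma \ref{real} gives $e_j$ with $d(e_j-e_j^2)<\eta$ and $|\tau(e_j)-t_j|<\eta$. Let $k_0=\bigoplus s_je_j$, summed over these $j$. This is a positive matrix over $A$ of norm at most $\beta+2\dt$. Moreover,
\begin{equation}\label{TV}
\mu_{k_0}|_{(0,\infty)}\text{ is within }3q\eta\text{ in total variation of the measure with mass }t_j\text{ at }s_j .
\end{equation}

\emph{Step 2: placing $e^{ik_0}$ inside $u_1$.}
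Let $(h_j)$ be a partition of unity on $\T$, with $h_j$ supported within $3\ep/4$ of $\lambda_j$. Let $\chi:[0,\infty)\to[0,1]$ be continuous, $0$ on $[0,\ep/2]$ and $1$ on $[\ep,\infty)$. Put $b_j=h_j(e^{ik_0})\chi(k_0)$. Since the $s_j$ lie in $\ep\Z$, we have $b_j=0$ for $j\notin\mathcal J$.

For $j\in\mathcal J$, choose a positive contraction $b_j'\in C^*(k_0)$ with $b_j'b_j=b_j$, given by a function supported in the set of $s>0$ for which $e^{is}$ is at arc distance less than $\ep$ from $\lambda_j$. By (\ref{TV}), $d(b_j')\le t_j+3q\eta$. Lemma \ref{div}, with $b=1$ and $n>1/\eta$, gives a positive contraction $c$ with $d(c)<\eta$ and $\phi(c)$ full. Then $d(b_j'\oplus c)<r_j$. By (C1) and (C2) there are $x_j,z_j$ with
$$x_j^*x_j=b_j,\qquad z_j^*z_j=\phi(c),\qquad x_j^*z_j=0,\qquad x_jx_j^*,\ z_jz_j^*\in A_j .$$
Put $x=\sum_{j\in\mathcal J}x_j$. The ranges are orthogonal, so $x^*x=\chi(k_0)$ and
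$$\Big\|\sum(u_1-\lambda_j)x_j\Big\|\le\ep,\qquad\Big\|\sum x_j(\lambda_j-e^{ik_0})\Big\|\le\ep .$$
Thus $\|u_1x-xe^{ik_0}\|\le2\ep$.

Define $k=x(k_0-\ep)_+x^*\in A_+$ and $w=u_1e^{-ik}$. We have $kx=x(k_0-\ep)_+$, and $k$ has the same spectral measure as $(k_0-\ep)_+$ on $(0,\infty)$. It follows that $\|(w-1)x\|\le3\ep$. With $p=xx^*$, the element $1+(1-p)(w-1)(1-p)$ is therefore within $6\ep$ of $w$. Let $v$ be the unitary in its polar decomposition. Then $\|v-w\|\le12\ep$. Since $pk=k$, we have $vk=kv=k$. Put $u_2=ve^{ik}$. Then $\|u_2-u\|\le13\ep$, and
\begin{equation}\label{split}
g(u_2)=g(v)+g(e^{ik})\quad\text{for all }g\in C(\T)\text{ with }g(1)=0 .
\end{equation}

\emph{Step 3: cutting $v$.}
By Lemma \ref{det}(2) and (3), there is $F'\in\Delta(v)$ with $F'=F-\tau(k)+o(1)$. By (\ref{split}) and (\ref{TV}),
$$F'-\tau(\ell(v))=\Phi-\tau(G(k))+o(1)=\Phi-\sum_jG(s_j)t_j+o(1)=o(1).$$
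For $i=1,3$, fix $g_i\in C_0(J_i)$ with values in $[0,1]$ and equal to $1$ on the middle half of $J_i$. By (\ref{split}), (\ref{TV}), (\ref{riem}) and (b),
$$\mu_v(J_i)\ge\tau(g_i(v))=\tau(g_i(u))-\sum_jg_i(\lambda_j)t_j+o(1)\ge\kappa\tau(g_i(u))+o(1)\ge\kappa\sigma+o(1).$$

Next we check that $J_1$ is full for $v$. Choose $\lambda_j$ within $\ep$ of the midpoint of $J_1$. In any nonzero representation there is a unit vector $\zeta$ in the range of $z_j$. We have $k\zeta=0$, so $w\zeta=u_1\zeta$ and $\|(v-\lambda_j)\zeta\|\le13\ep$. Thus the spectrum of $v$ meets $J_1$ when $q$ is large.

For large $q$, Lemma \ref{cut} now applies to $v$, with $\kappa\sigma/2$ in place of $\sigma$. The resulting $v_1$ has a logarithm $h'$ with spectrum in $[\alpha,\dt]$, and $h'k=0$. Put $h=h'+k$. Then $\spec(h)\subset[\alpha,\beta+2\dt]$ and $e^{ih}=v_1e^{ik}$. So $\|u-e^{ih}\|\le4\dt+13\ep\le5\dt$ for large $q$.
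\end{proof}

\begin{thm}\label{simple}
Let $A$ be a unital simple pure $C^*$-algebra and let $u\in U_0(A)$. For every $\ep>0$ there is $h\in A_{s.a.}$ with
$$\|u-e^{ih}\|<\ep\quad\text{and}\quad\|h\|\le\cel(u).$$
In particular, $\cer(A)\le1+\ep$. Moreover,
$$\max\{\cel(u),\pi\}=\inf\{R\ge\pi:\ u\text{ is }R\text{-admissible}\}.$$
\end{thm}

\begin{proof}
Suppose that $u$ is $R$-admissible with $R\ge\pi$, and let $0<\dt<1/10$. If $e^{is}\notin\spec(u)$ for some $s\in(2\pi-R-6\dt,R+3\dt)$, then the logarithm of $u$ with values in $(s-2\pi,s)$ has norm at most $R+6\dt$. Otherwise, by simplicity, every open arc in $\Gamma$ is full for $u$. Then (a) of Lemma \ref{main} holds for every $\ep_0$, and (b) holds for some $\sigma>0$.

In both cases $\|u-e^{ih}\|\le5\dt$ for some $h$ with $\|h\|\le R+6\dt$. Let $\dt\to0$ and rescale $h$. This shows that $u$ is a limit of exponentials with $\|h\|\le R$, and so $\cel(u)\le R$.

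Together with Lemma \ref{det}(4), this proves the formula. It also proves the first assertion when $\cel(u)\ge\pi$: let $R$ decrease to $\cel(u)$ and rescale again. When $\cel(u)<\pi$, take the principal logarithm.
\end{proof}

In a non-simple algebra, the spectrum of $u$ may be small in some quotients. One extra exponential repairs this.

\begin{lem}\label{flat}
Let $u\in U_0(A)$, let $q\ge11$ be odd, and let $\eta>0$. There are $u'\in U_0(A)$ and $k\in A_{s.a.}$ with $\|u-u'\|\le9/q$ and $\|k\|\le\pi$, such that $w=u'e^{ik}$ has the following properties. First, $\Delta(w)=\Delta(u')$. Second, each $q$-th root of unity $\lambda$ lies in the spectrum of $w$ in every nonzero representation, and $\mu_w(\{\lambda\})\ge(1-\eta)/q$.
\end{lem}

\begin{proof}
Let $\lambda_j$ be the $q$-th roots of unity, and let $\Omega=\{\omega_j\}$ be the set of midpoints between them. Put $\theta=1/q$. Let $g_j:\T\to[0,1]$ be continuous and supported within $\theta/4$ of $\omega_j$, with $g_j(\omega_j)=1$. Apply Lemma \ref{div} to $g_j(u)$, with $n=2$, to obtain $c_j$ and $c_j'$. Put $u_1=u\exp(i\theta\sum c_j)$.

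We claim that $\spec(u_1)\not\subset\Omega$ in every nonzero representation. Suppose that this fails in some representation. Let $\mathcal H_j$ be the spectral subspace of $u$ for the closed arc of radius $\theta/4$ about $\omega_j$. It reduces $u_1$ and carries $c_j$ and $c_j'$. On the complement of $\bigoplus\mathcal H_j$ we have $u_1=u$, so this complement is zero. Choose $j$ with $\mathcal H_j\ne0$.

On $\mathcal H_j$ we have $\|u_1-\omega_j\|\le5\theta/4$. So $u_1=\omega_j$ and $u=\omega_je^{-i\theta c_j}$ there. This forces $\|c_j\|\le1/4$. By Lemma \ref{div}, $\|g_j(u)\|\le1/2$, and so $\omega_j\notin\spec(u)$. Thus $c_j$ is invertible on $\mathcal H_j$, and $c_j'=0$. This is impossible, because $c_j$ and $c_j'$ have the same norm in every representation. The claim follows.

Since $A$ is unital, the claim gives $g\in C(\T)$ vanishing near $\Omega$ such that $g(u_1)$ is full. Let $\eta'=\eta/(2q+1)$. Apply Lemma \ref{thin}, with tolerance $\eta'$, to arcs about the $\omega_j$ of length at most $1/q$ that miss the support of $g$. Call the result $u_2$.

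Let $I_j$ be the component of $\T\setminus\Omega$ containing $\lambda_j$. Choose $f_j\in C_c(I_j)$, with values in $[0,1]$, equal to $1$ on the part of $I_j$ outside those arcs. The elements $b_j=f_j(u_2)$ are mutually orthogonal, and $\sum\tau(b_j)>1-\eta'$. In each nonzero representation some $b_j$ has norm one. Let $u'=\nu(u_2)$, where $\nu:\T\to\T$ is continuous, maps each $\overline{I_j}$ into itself, and equals $\lambda_j$ on the support of $f_j$. Then $\|u-u'\|\le9/q$, and $u'$ acts as $\lambda_j$ on $\her(b_j)$.

Apply Lemma \ref{div} to $b_j$, with $n=q$ and tolerance $\eta'$. Index the resulting elements as $c_{j,l}$, $|l|\le(q-1)/2$. Put
$$k_j=\sum_l\frac{2\pi l}{q}c_{j,l},\qquad k=\sum_jk_j .$$
Since $\tau(k_j)=0$, repeated use of Lemma \ref{det}(2) gives $\Delta(w)=\Delta(u')$. The elements $u'$ and $c_{j,l}$ all commute. On the part of their joint spectrum where $c_{j,l}=1$, we have $w=\lambda_je^{2\pi il/q}$. This gives the assertion about the spectrum, and also $\mu_w(\{\lambda\})\ge\frac1q\sum_j(\tau(b_j)-2\eta')\ge(1-\eta)/q$.
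\end{proof}

\begin{thm}\label{general}
Let $A$ be a unital pure $C^*$-algebra and let $u\in U_0(A)$. For every $\ep>0$ there are $h,k\in A_{s.a.}$ with
$$\|u-e^{ih}e^{ik}\|<\ep,\qquad\|h\|\le\pi+\|\Delta(u)\|,\qquad\|k\|\le\pi .$$
In particular, $\cer(A)\le2+\ep$ and $\|\Delta(u)\|\le\cel(u)\le\|\Delta(u)\|+2\pi$.
\end{thm}

\begin{proof}
Let $0<\dt<1/10$, $R=\pi+\|\Delta(u)\|+\dt$ and $\sigma=\dt/(8\pi)$. Let $\ep_0$ be given by Lemma \ref{main}. Take $u'$, $k$ and $w$ from Lemma \ref{flat}, with $q$ large and $\eta=1/q$. Then $w$ satisfies (a) and (b) of Lemma \ref{main}.

The mean of $L^+_R$ over the $q$-th roots of unity is at least $R-\pi-2\pi/q$. Therefore $\int L_R^+\,d\mu_w\ge R-\pi-4\pi/q$. Likewise $\int L^-_{-R}\,d\mu_w\le-(R-\pi-4\pi/q)$. By Lemma \ref{det}(3), $\|\Delta(w)\|<\|\Delta(u)\|+\dt/2$ for large $q$. So $w$ is $R$-admissible for large $q$.

Lemma \ref{main} gives $h$ with $\|h\|\le R+2\dt$ and $\|u-e^{ih}e^{-ik}\|\le5\dt+9/q$. Take $\dt$ small and rescale $h$. The lower bound for $\cel(u)$ is Lemma \ref{det}(4).
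\end{proof}

\section{Exponential length in $CU(A)$}

\begin{thm}\label{CU}
Let $A$ be a unital pure $C^*$-algebra with $QT(A)=T(A)$.
\begin{itemize}
\item[(1)] $\cel_{CU}(A)\le2\pi$. If $A$ is simple, every $u\in CU(A)$ is a limit of exponentials $e^{ih}$ with $\|h\|\le2\pi$.
\item[(2)] If $\rho(K_0(A))$ is not dense in $\Aff(T(A))$, then $\cel_{CU}(A)=2\pi$.
\item[(3)] If $\rho(K_0(A))$ is dense and $A$ is simple, then $\cel(A)=\cel_{CU}(A)=\pi$.
\end{itemize}
\end{thm}

\begin{proof}
(1) Combine Lemma \ref{det}(5) with Theorems \ref{general} and \ref{simple}.

(2) Let $\theta>0$. The functions $\tau(b)$ with $b\in A$, $0\le b\le\theta$, generate a dense subgroup of $\Aff(T(A))$. So one of them is at positive distance from $\rho(K_0(A))$; take $\theta<1$. By Lemma \ref{div}, there are $\eta>0$ and a positive contraction $e\in A$ such that $d(e-e^2)<\eta$, $\|\tau(e)\|<2\theta$, and $\tau(e)$ is at distance greater than $\eta$ from $\rho(K_0(A))$.

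Suppose that $\cel(e^{2\pi ie})<R<2\pi$. The functions $L^+_R$ and $L^-_{-R}$ vanish at $1$ and are bounded by $2\pi$. The spectral measure of $e^{2\pi ie}$ has mass less than $\eta$ away from $1$. By Lemma \ref{det}(4) and (2), some element of $2\pi\tau(e)+2\pi\rho(K_0(A))$ has norm at most $2\pi\eta$. This contradicts the choice of $e$. Thus $\cel(e^{2\pi ie})\ge2\pi$.

By \cite{CP}, there is $y\in A_{s.a.}$ with $\|y\|<2\theta$ and $\tau(y)=\tau(e)$ for all $\tau\in T(A)$. By (\ref{inCU}), $e^{2\pi ie}e^{-2\pi iy}\in CU(A)$. Its length is at least $2\pi-4\pi\theta$.

(3) Let $u\in U_0(A)$ and $\pi<R<2\pi$. If $\spec(u)$ misses a point of the arc $(2\pi-R,R)$, then $u$ has a logarithm of norm at most $R$. Otherwise, divide this arc into three consecutive windows $J_-$, $W$, $J_+$, which are all full for $u$. By (\ref{ell1}),
$$L^-_{-R}+2\pi1_{J_-}\le\ell_W\le L^+_R-2\pi1_{J_+}.$$
Since $\Delta(u)$ is dense, it contains functions arbitrarily close to $\tau(\ell_W(u))$. So $u$ is $R$-admissible, and $\cel(u)\le R$ by Theorem \ref{simple}. Hence $\cel(A)\le\pi$.

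For the lower bound, take $c_1,c_2$ from Lemma \ref{div} with $b=1$ and $n=2$. Then $e^{i\pi(c_1-c_2)}$ lies in $CU(A)$ and has $-1$ in its spectrum.
\end{proof}

\begin{cor}
If $A$ is unital, simple and pure, and has a unique quasitrace, then $\cel(A)\le2\pi$. In particular, $\cel(\JS)=2\pi$.
\end{cor}

\begin{proof}
We have $L^+_{2\pi}-L^-_{-2\pi}\ge2\pi$, and $\Delta(u)\subset\R$ contains a coset of $2\pi\Z$. So every $u\in U_0(A)$ is $2\pi$-admissible. For $\JS$, the lower bound is Theorem \ref{CU}(2); it is also in \cite{LLV}.
\end{proof}

\section{Examples}

\begin{exm}[Simplicity is needed in Theorem \ref{simple}]
Let $A$ consist of the pairs $(f,g)\in C([0,1],\JS)\oplus C([0,1],M_2(\JS))$ with
$$g(0)=\diag(f(0),f(1))\quad\text{and}\quad g(1)\in1_2\otimes\JS .$$
This algebra is $\JS$-stable. Let $u=(e^{4\pi it},1)$. The loops $r\mapsto\diag(1,e^{4\pi ir})$ and $r\mapsto e^{2\pi ir}1_2$ are homotopic in $U(2)$. A based homotopy $g_r(t)$ between them gives a path $(e^{4\pi irt},g_r(t))$ from $1$ to $u$. So $u\in U_0(A)$.

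Suppose that $\|u-e^{ih}\|<1$ with $h=(h_1,h_2)$. Self-adjoint elements of $\JS$ have connected spectrum. So there is an integer $n$ such that $\spec(h_1(t))$ is within $\pi/3$ of $4\pi t+2\pi n$ for all $t$. The spectrum of $h_2(t)$ stays within $\pi/3$ of $2\pi\Z$. At $t=0$ it has points near $2\pi n$ and near $2\pi n+4\pi$. By continuity of the spectral projections, the same is true at $t=1$. This contradicts the connectedness of $\spec(h_2(1))$.
\end{exm}

\begin{exm}[The condition on quasitraces is needed in Theorem \ref{CU}]
By \cite{OAI}, there is a unital simple stably finite $C^*$-algebra $D$ whose minimal tensor product with $C^*_r(\mathbb F_2)$ is properly infinite. Thus $D$ has a normalized $2$-quasitrace $\tau$ and no tracial state. This example is the only place where we use \cite{OAI}.

Let $B$ be a unital simple inductive limit of algebras $C([0,1],M_n)$, with diagonal connecting maps, which has two distinct tracial states $\sigma_1,\sigma_2$ \cite{Go}. After tensoring with a UHF-algebra, we may assume that $B$ is $\JS$-stable. Then $A=D\otimes B$ is simple and $\JS$-stable. It has no tracial state, so $CU(A)=U_0(A)$ by (\ref{inCU}).

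On $C([0,1],M_n(D))$, integrate $\tau/n$ against the probability measure defined by $\sigma_i$. This defines compatible quasitraces, and hence $\tau_i\in QT(A)$ extending $\sigma_i$. Since $[0,1]$ is connected, $\tau_1$ and $\tau_2$ agree on $K_0(A)$. By Lemma \ref{det}, every $h\in B_{s.a.}$ satisfies
$$\cel(e^{ih})\ge\|\Delta(e^{ih})\|\ge\tfrac12|\sigma_1(h)-\sigma_2(h)| .$$
Therefore $\cel_{CU}(A)=\infty$.
\end{exm}

It remains to show that pureness is needed. The initial obstruction below plays the finite dimension of the space of exponents against the cohomology of a loop group. This idea goes back to Phillips' work on homogeneous algebras \cite{P2}. We carry the obstruction to a simple limit by Villadsen's Euler class method \cite{V}. For recent constructions of this kind, see \cite{ELN2,To1,To2}.

For a Hermitian vector bundle $V$ over a compact space $X$, let $A(X,V)$ be the algebra of continuous sections of $\mathrm{End}(V)$. We use \v Cech cohomology with rational coefficients.

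\begin{df}
A \emph{$k$-obstruction} for a unitary $u\in A(X,V)$ is a nonzero class $c\in H^*(X)$ with the following property. If $f:Y\to X$ is a continuous map from a compact Hausdorff space, and $f^*u$ is at distance less than $1$ from a product of $k$ exponentials in $A(Y,f^*V)$, then $f^*c=0$.
\end{df}

A unitary with a $k$-obstruction is at distance at least $1$ from all products of $k$ exponentials. Obstructions are preserved under pullback along a projection $X\times X'\to X$.

\begin{lem}\label{seed}
Let $X$ be a closed connected manifold, let $V=\C^2\oplus V'$ be a bundle of rank $n$ over $X$, and let $k\ge1$. For a suitable $N$, some element of $CU(A(X\times(S^2)^N\times\T,V))$ has a $k$-obstruction.
\end{lem}

\begin{proof}
Choose $m$ with $2m>\dim X+kn^2$, and put $N=2m$. Let $p\in C(S^2,M_2)$ be the Bott projection, and let $p_0\in M_2$ be a constant projection of rank one. For $y\in(S^2)^N$ and $s\in[0,1]$, put
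$$U(y,s)=\Big(e^{-2\pi iNsp_0}\prod_{j=1}^Ne^{2\pi isp(y_j)}\Big)\oplus1_{V'} .$$
Let $t(e^{i\theta})=|\theta|/\pi$ for $|\theta|\le\pi$, and let $u=U(y,t(z))$, where $z\in\T$. By (\ref{inCU}), $u$ lies in the closed commutator subgroup. Under Bott periodicity, the loop $s\mapsto U(y,s)$ gives a $K^0$-class whose first Chern class $x$ is the sum of the generators of $H^2$ of the $N$ spheres. So $x^N\ne0$. We show that $c=x^N\times[\T]$ is a $k$-obstruction, where $[\T]$ generates $H^1(\T)$.

Let $f$ and $Y$ be as in the definition, with $\|f^*u-\prod_{j=1}^ke^{ih_j}\|<1$. Form a loop of invertibles in $A(Y,f^*V)$ from three paths:
\begin{itemize}
\item the path $s\mapsto U(y,st(z))$ from $1$ to $f^*u$;
\item the straight segment from $f^*u$ to $\prod e^{ih_j}$;
\item the path $s\mapsto\prod e^{i(1-s)h_j}$ back to $1$.
\end{itemize}
Let $\xi\in H^2(Y)$ be the first Chern class of the resulting element of $K^0(Y)$.

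Let $Y_0$ and $Y_1$ be the subsets where $z=1$ and $z=-1$. On them $f^*u=1$. So the last two paths form a loop, which is pulled back from a compact subset of the total space of $\mathrm{End}(V)_{s.a.}^{\oplus k}$ over $X$. This total space has dimension less than $2m$. The first path is constant over $Y_0$ and has class $x$ over $Y_1$. Hence $\xi^m=0$ on $Y_0$ and $(x-\xi)^m=0$ on $Y_1$.

By the binomial formula, $x^N=P+P'$ in $H^*(Y)$, where $P$ is a multiple of $\xi^m$ and $P'$ is a multiple of $(x-\xi)^m$. Thus $P$ restricts to $(0,x^N)$ on $Y_0\sqcup Y_1$. Consider the Mayer--Vietoris sequence for the preimages of the two closed semicircles from $1$ to $-1$. Up to sign, $f^*c$ is the image of $(0,x^N)$ under the connecting map. This class extends to $Y$, so $f^*c=0$.
\end{proof}

\begin{lem}\label{persist}
Let $X$ be a closed manifold and let $V$ have rank $n$. Suppose that $u\in A(X,V)$ has a $k$-obstruction $c$. Let $u_0\in M_r$ be a unitary, and let $\zeta$ be the tautological line bundle over $\C P^M$, where $M\ge knr$. Then
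$$u\oplus(u_0\otimes1_\zeta)\in A\big(X\times\C P^M,\ V\oplus(\C^r\otimes\zeta)\big)$$
has a $k$-obstruction.
\end{lem}

\begin{proof}
Let $e$ be the Euler class of $\mathcal E=\mathrm{Hom}(\C^r\otimes\zeta,V)^{\oplus k}$, a bundle of rank $knr$. In the K\"unneth decomposition of $ce$, the coefficient of $c_1(\zeta)^{knr}$ is $\pm c$. So $ce\ne0$.

Suppose that the pullback of the given unitary along $f:Y\to X\times\C P^M$ is at distance less than $1$ from $\prod_{j=1}^ke^{ih_j}$. The off-diagonal corners of the $h_j$ form a section of $f^*\mathcal E$. On its zero set $Y_0$, all the $h_j$ are block diagonal. So over $Y_0$, the unitary $f^*u$ is at distance less than $1$ from a product of $k$ exponentials. Hence $f^*c$ vanishes on $Y_0$.

By continuity of \v Cech cohomology, $f^*c$ vanishes on a closed neighbourhood $Y_1$ of $Y_0$. The section has no zero on $Y_2=\overline{Y\setminus Y_1}$, so $f^*e$ vanishes on $Y_2$. Since $Y=Y_1\cup Y_2$, we get $f^*(ce)=0$.
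\end{proof}

\begin{thm}
There is a unital simple AH-algebra $A$ with a unique tracial state and the following property. For every $k$, some $u_k\in CU(A)$ is at distance at least $1$ from all products of $k$ exponentials. In particular, $\cer(A)=\cel_{CU}(A)=\infty$.
\end{thm}

\begin{proof}
Let $X_0$ be a point and $V_0=\C^2$. Suppose that $A_i=A(X_i,V_i)$ has been constructed for $i<k$, where each $X_i$ is a closed connected manifold and a direct factor of the next. Suppose also that, for $1\le j<k$, the image in $A_{k-1}$ of some $u_j\in CU(A_j)$ has a $j$-obstruction.

Choose a nonempty finite set $S\subset X_{k-1}$ whose image in each $X_i$, $i<k$, is $1/k$-dense. Put
$$X'=X_{k-1}\times\C P^M,\qquad V'=V_{k-1}\oplus\bigoplus_{x\in S}(V_{k-1})_x\otimes\zeta .$$
Map $A_{k-1}$ into $A(X',V')$ by $a\mapsto a\oplus\bigoplus_{x\in S}a(x)\otimes1_\zeta$. If $M$ is large, Lemma \ref{persist} shows that the image of each $u_j$, $j<k$, still has a $j$-obstruction. Let $X_k=X'\times(S^2)^N\times\T$ and $u_k$ be given by Lemma \ref{seed}, and let $V_k$ be the pullback of $V'$. This completes the induction. The connecting maps are unital and injective. Let $A=\varinjlim A_k$.

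By the choice of the sets $S$, the image of a nonzero element of $A_i$ eventually vanishes nowhere. So $A$ is simple. Each connecting map at least halves the oscillation of the normalized fibrewise trace of an element. So $A$ has a unique tracial state.

If $u_k$ were at distance less than $1$ from a product of $k$ exponentials in $A$, the same would be true in some $A_i$. This is excluded by its $k$-obstruction. Finally, $\cel(u_k)\ge k\pi$ by Definition \ref{Dunit}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BH} B. Blackadar and D. Handelman, {\em Dimension functions and traces on $C^*$-algebras}, J. Funct. Anal. {\bf 45} (1982), 297--340.
\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, {\em Classifying $*$-homomorphisms I: Unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.
\bibitem{CP} J. Cuntz and G. K. Pedersen, {\em Equivalence and traces on $C^*$-algebras}, J. Funct. Anal. {\bf 33} (1979), 135--164.
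\bibitem{ELN1} G. A. Elliott, C. G. Li and Z. Niu, {\em Classification of reduced free products of nuclear $C^*$-algebras}, arXiv:2610.36459.
\bibitem{ELN2} G. A. Elliott, C. G. Li and Z. Niu, {\em A simple separable $C^*$-algebra which is not singly generated}, arXiv:2608.13707.
\bibitem{ERS} G. A. Elliott, L. Robert and L. Santiago, {\em The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. {\bf 133} (2011), 969--1005.
\bibitem{Go} K. R. Goodearl, {\em Notes on a class of simple $C^*$-algebras with real rank zero}, Publ. Mat. {\bf 36} (1992), 637--654.
\bibitem{Ha} U. Haagerup, {\em Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. {\bf 36} (2014), 67--92.
\bibitem{HS} P. de la Harpe and G. Skandalis, {\em D\'eterminant associ\'e \`a une trace sur une alg\`ebre de Banach}, Ann. Inst. Fourier {\bf 34} (1984), 241--260.
\bibitem{LLV} C. G. Li, L. Li and I. Vel\'azquez Ruiz, {\em $C^*$ exponential length of commutators unitaries in AH-algebras}, J. Noncommut. Geom. {\bf 15} (2021), 841--887.
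\bibitem{L1} H. Lin, {\em Exponential rank of $C^*$-algebras with real rank zero and the Brown--Pedersen conjectures}, J. Funct. Anal. {\bf 114} (1993), 1--11.
\bibitem{L2} H. Lin, {\em Exponential rank and exponential length for $\JS$-stable simple $C^*$-algebras}, arXiv:1301.0356.
\bibitem{L3} H. Lin, {\em Strict comparison and stable rank one}, arXiv:2301.09250.
\bibitem{MP} R. B. Melrose and P. Piazza, {\em Families of Dirac operators, boundaries and the $b$-calculus}, J. Differential Geom. {\bf 46} (1997), 99--180.
\bibitem{OAI} OpenAI, {\em A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness}, preprint, September 2026, github.com/openai/math.
\bibitem{PW} Q. Pan and K. Wang, {\em About the bound of the $C^*$ exponential length}, arXiv:1212.6809.
\bibitem{P1} N. C. Phillips, {\em Approximation by unitaries with finite spectrum in purely infinite $C^*$-algebras}, J. Funct. Anal. {\bf 120} (1994), 98--106.
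\bibitem{P2} N. C. Phillips, {\em How many exponentials?}, Amer. J. Math. {\bf 116} (1994), 1513--1543.
\bibitem{P3} N. C. Phillips, {\em Real rank and exponential length of tensor products with $\mathcal O_\infty$}, J. Operator Theory {\bf 47} (2002), 117--130.
\bibitem{Ri} J. R. Ringrose, {\em Exponential length and exponential rank in $C^*$-algebras}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 121} (1992), 55--71.
\bibitem{R1} M. R\o rdam, {\em On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. {\bf 107} (1992), 255--269.
\bibitem{R2} M. R\o rdam, {\em The stable and the real rank of $\JS$-absorbing $C^*$-algebras}, Internat. J. Math. {\bf 15} (2004), 1065--1084.
\bibitem{Th} H. Thiel, {\em Ranks of operators and pureness of $C^*$-algebras}, arXiv:2610.06761.
\bibitem{To1} A. S. Toms, {\em Schubert calculus and uniform property $\Gamma$}, arXiv:2606.12188.
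\bibitem{To2} A. S. Toms, {\em A simple $C^*$-algebra which is not $K_1$-injective}, arXiv:2609.09535.
\bibitem{V} J. Villadsen, {\em On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. {\bf 12} (1999), 1091--1102.
\bibitem{W} W. Winter, {\em Nuclear dimension and $\JS$-stability of pure $C^*$-algebras}, Invent. Math. {\bf 187} (2012), 259--342.
\end{thebibliography}

\end{document}
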